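\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rk}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\vp}{\varphi}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Nilpotent Lie algebras are not rigid]{Nilpotent Lie algebras, implicit functions, and Vergne's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nilpotent Lie algebras, rigid Lie algebras, equations in algebras, derivations, linear deformations}
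\subjclass[2020]{17B30, 17B40, 17B56, 14L30}

\begin{abstract}
We study deformations of finite-dimensional Lie algebras over an algebraically closed field of characteristic zero. We prove Vergne's conjecture: no nilpotent Lie algebra of dimension greater than one is rigid. More generally, the derived subalgebra of a rigid Lie algebra with nonzero center has codimension at most one. The proof rests on a lower bound for the dimension of the algebra of derivations. We obtain it by solving a linear equation with a parameter and letting the parameter tend to zero.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

We work with finite-dimensional Lie algebras over an algebraically closed field $\F$ of characteristic zero. The Lie products on a fixed $n$-dimensional space form an affine variety, and the isomorphism classes are the orbits of $\GL_n$ on it. A Lie algebra is called \textit{rigid} if its orbit is Zariski open. Semisimple algebras are rigid, and so are many solvable ones. \textit{Vergne's conjecture}, named after her work \cite{Ver} of 1970, asserts that a nilpotent Lie algebra of dimension greater than one is never rigid. We prove this conjecture in Theorem \ref{tVergne}.

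Cohomology alone does not decide the question. By a theorem of Dixmier \cite{Dix}, such an algebra $L$ has $H^2(L,L)\ne0$, but Richardson \cite{Ric} found rigid algebras whose second cohomology is nonzero. The main general result so far is due to Carles \cite{Car}: in a counterexample, all derivations of $L$ and of its ideals of codimension one would be nilpotent. As far as we know, this remaining case had been handled only in small dimensions and for particular families, see \S\ref{ssEarlier}.

\medskip

In Section \ref{sEq} we solve a linear equation which, in the nilpotent case, is of the kind covered by the implicit function theorem of Bahturin and Olshanskii \cite{BO}. That theorem says that equations over a nilpotent algebra can be solved by polynomial formulas as long as their Jacobian has maximal rank. We let the Jacobian of our equation depend on a character of $L$ and look at the place where it vanishes. The solution has a pole there. Since poles fill hypersurfaces, $L$ acquires many derivations:
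\[
\dim\Der L\ \ge\ \dim L+\dim L/[L,L]-1 .
\]

In Section \ref{sId} we turn to the ideals of codimension one. If $L$ is rigid, the above bound forces all of them to be isomorphic. On the other hand, these ideals form a projective space, and we show that they cannot all be isomorphic unless they have a derivation with nonzero trace. Such a derivation deforms $L$ into an algebra which is not unimodular.

The two parts are put together in Section \ref{sMain}. The argument applies to every Lie algebra with nonzero center whose derived subalgebra has codimension at least two, and it always produces a deformation that is linear in the parameter (Theorem \ref{tMain}).

\section{Equations with a parameter and derivations}\label{sEq}

\subsection{Notation and standard facts}\label{ssNot}

Throughout, $L$ is a Lie algebra of dimension $n\ge1$. A \textit{character} of $L$ is a linear function $L\to\F$ vanishing on $[L,L]$. The characters form a vector space $X$, and we put
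\[
d=\dim X=\dim L/[L,L].
\]
The function $a\mapsto\tr\ad a$ is a character, and $L$ is \textit{unimodular} if this character is zero.

Algebraic varieties are reduced, but may be reducible. We use the following facts, for which we refer to \cite{Bor} and \cite{Har}.

\begin{enumerate}
\item[(a)] The image of a morphism is constructible. If all nonempty fibers have dimension $r$, then the dimension of the source exceeds that of the image by $r$.
\item[(b)] A function on a normal irreducible variety which is regular outside a closed subset of codimension at least $2$ extends to a regular function on the whole variety.
\item[(c)] An orbit of an algebraic group is locally closed. In characteristic zero, it is isomorphic to the quotient of the group by a stabilizer.
\item[(d)] The Lie algebra of $\Aut L$ is $\Der L$. In characteristic zero, it follows that $\dim\Aut L=\dim\Der L$.
\end{enumerate}

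\subsection{A nonsingular equation}\label{ssNS}

For a system of polynomial equations with coefficients in a nilpotent algebra, the \textit{Jacobian matrix} of \cite{BO} is made of the scalar coefficients of the unknowns in the linear terms. It is proved in \cite[\S\S1.2, 1.3]{BO} that a square system with invertible Jacobian has exactly one solution, and that for a Jacobian of maximal rank, repeated substitution expresses the solutions as polynomials in the free unknowns.

We consider the linear equation
\begin{equation}\label{eMain}
\lambda u+[y,u]=v,
\end{equation}
with unknown $u$, where $\lambda\in\F$ and $y,v\in L$. Its Jacobian matrix is $[\lambda]$. Let $L$ be nilpotent of class $c$ and $\lambda\ne0$. Substituting $u=\lambda^{-1}(v-[y,u])$ into itself, we find the unique solution
\begin{equation}\label{eSol}
u=\sum_{k=0}^{c-1}(-1)^k\lambda^{-k-1}(\ad y)^k v .
\end{equation}
What matters for us is the behavior of this formula near $\lambda=0$.

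We will take $\lambda=\xi(y)$, where $\xi$ runs over $X$. For $a\in L$, set
\[
\rho_\xi(a)=\xi(a)\cdot\mathrm{id}_L+\ad a .
\]
Since $\xi$ is a character, $\rho_\xi$ is a representation of $L$, and (\ref{eMain}) reads $\rho_\xi(y)u=v$. Let us call $\xi$ \textit{singular} if none of the operators $\rho_\xi(y)$, $y\in L$, is invertible, and denote by $S$ the set of singular characters.

\begin{lemma}\label{lSing}
The set $S$ is finite and contains $0$. If $L$ is nilpotent, then $S=\{0\}$.
\end{lemma}

\begin{proof}
No operator $\ad y$ is invertible, so $0\in S$. Regard $\det(T+\ad y)$ as a monic polynomial in $T$ over the ring of polynomial functions of $y\in L$. A character is singular precisely when it is a root of this polynomial. The ring is a domain, so there are at most $n$ roots. If $L$ is nilpotent and $\xi\ne0$, choose $y$ with $\xi(y)\ne0$. Then (\ref{eSol}) gives the inverse of $\rho_\xi(y)$.
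\end{proof}

\begin{ex}\label{exA}
Let $A$ be the algebra with basis $e,f$ and product $[e,f]=f$. If $\xi(e)=-1$ and $\xi(f)=0$, then all operators $\rho_\xi(y)$ annihilate $f$, so $\xi$ is singular. This accounts for the equation without solutions given in \cite[\S1.4]{BO}.
\end{ex}

\subsection{Twisted derivations}

A linear map $\delta:L\to L$ will be called a \textit{$\xi$-derivation} if
\begin{equation}\label{eTw}
\delta([a,b])=\rho_\xi(a)\delta(b)-\rho_\xi(b)\delta(a)\qquad(a,b\in L).
\end{equation}
For $\xi=0$ these are the usual derivations. Since $\rho_\xi$ is a representation, each $u\in L$ gives a $\xi$-derivation
\[
\delta_{\xi,u}(a)=\rho_\xi(a)u=\xi(a)u+[a,u].
\]
Consider the polynomial map
\[
\Phi:X\times L\to X\times\End L,\qquad \Phi(\xi,u)=(\xi,\delta_{\xi,u}),
\]
and let $Y$ be the closure of its image. This is an irreducible affine variety, and (\ref{eTw}) holds at each point $(\xi,\delta)$ of $Y$. Denote by $Y^\circ$ the open part of $Y$ where $\xi\notin S$. On this part, $u$ is an implicit function of $\xi$ and $\delta$.

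\begin{lemma}\label{lImpl}
Let $d\ge1$. There is a regular map $\psi:Y^\circ\to L$ such that $\psi(\xi,\delta_{\xi,u})=u$ for all $\xi\notin S$ and $u\in L$. Moreover, $\dim Y=n+d$.
\end{lemma}

\begin{proof}
For $y\in L$, let $Y_y$ be the open subset of $Y$ on which $\rho_\xi(y)$ is invertible. These subsets cover $Y^\circ$. On $Y_y$ we solve (\ref{eMain}) with $\lambda=\xi(y)$ and $v=\delta(y)$, that is, we put
\[
\psi_y(\xi,\delta)=\rho_\xi(y)^{-1}\delta(y).
\]
This map is regular, by (\ref{eSol}) if $L$ is nilpotent and by Cramer's rule in general. We have $\psi_y(\xi,\delta_{\xi,u})=u$, whatever $y$ is. Since the image of $\Phi$ is dense in $Y$, the maps $\psi_y$ agree on the intersections of their domains and define $\psi$.

By Lemma \ref{lSing}, $(X\setminus S)\times L$ is a nonempty open subset of $X\times L$. We have just seen that $\Phi$ is injective on it. Hence $\dim Y=d+n$.
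\end{proof}

\begin{theorem}\label{tDer}
If $L$ has nonzero center and $d\ge1$, then
\[
\dim\Der L\ge n+d-1 .
\]
\end{theorem}

\begin{proof}
Let $Y_0$ be the closed subset of $Y$ given by $\xi=0$. By (\ref{eTw}), it is contained in $\{0\}\times\Der L$. So it suffices to refute the assumption that $Y_0$ has codimension at least $2$ in $Y$.

Choose a polynomial $g$ on $X$ which vanishes on the finite set $S\setminus\{0\}$ and has $g(0)=1$. (For nilpotent $L$ one takes $g=1$.) Let $W$ be the affine open subset of $Y$ where $g(\xi)\ne0$. Then $W\setminus Y_0\subset Y^\circ$. Choose also a nonzero central element $z$ and a linear function $\ell$ on $L$ with $\ell(z)=1$.

The function $\ell\circ\psi$ is regular on $W\setminus Y_0$. The normalization of $W$ is finite over $W$, so the preimage of $Y_0$ in it still has codimension at least $2$. By \S\ref{ssNot}(b), $\ell\circ\psi$ becomes regular on the normalization. In other words, it is integral over the ring $\F[W]$. Thus there are $c_1,\dots,c_m\in\F[W]$ such that
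\begin{equation}\label{eInt}
\ell(u)^m+c_1(\xi,\delta_{\xi,u})\,\ell(u)^{m-1}+\dots+c_m(\xi,\delta_{\xi,u})=0
\end{equation}
whenever $\xi\ne0$ and $g(\xi)\ne0$. The left-hand side is a regular function on the irreducible variety of all pairs $(\xi,u)$ with $g(\xi)\ne0$. Therefore (\ref{eInt}) holds for $\xi=0$ as well.

Now take $\xi=0$ and $u=sz$, where $s\in\F$. Then $\delta_{\xi,u}=0$ and $\ell(u)=s$. So every $s\in\F$ is a root of the monic polynomial
\[
T^m+c_1(0,0)T^{m-1}+\dots+c_m(0,0),
\]
which is impossible.
\end{proof}

\begin{ex}\label{exSharp}
The bound is attained for every $d\ge1$. Let $B$ be the direct product of $d-1$ copies of the algebra $A$ from Example \ref{exA}. It has zero center and only inner derivations. A derivation of $L=B\times\F$ is uniquely the sum of an inner derivation of $B$ and a linear map from $L/[L,L]$ to the center. Hence $\dim\Der L=(n-1)+d$.
\end{ex}

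Theorem \ref{tDer} says that the space of outer derivations has dimension at least $\dim Z(L)+d-1$, where $Z(L)$ is the center. That this space is nonzero was proved by T\^og\^o \cite{Tog}. The use of representations twisted by a character goes back to Dixmier \cite{Dix}. The form of the bound is familiar from commutative algebra: a nonzero module of finite length over a regular local ring of dimension $d$, with $r$ generators, needs at least $r+d-1$ relations (see \cite{EN}).

\section{Ideals of codimension one}\label{sId}

\subsection{Linear deformations}\label{ssLin}

The ideals of codimension one in $L$ are the kernels of nonzero characters. So they are the points of a projective space $\PP=\PP(X)$ of dimension $d-1$.

Let $I$ be such an ideal. Fix $y\in L\setminus I$, so that $L=I\oplus\F y$ as a vector space. For $D\in\Der I$, let $I(D)$ be the Lie algebra on this space in which $I$ keeps its product and $[y,a]=Da$ for $a\in I$. Then $L=I(D_0)$, where $D_0$ is the restriction of $\ad y$ to $I$. Every $D\in\Der I$ defines a \textit{linear deformation}
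\begin{equation}\label{eDef}
L_t=I(D_0+tD),\qquad t\in\F,
\end{equation}
of the algebra $L=L_0$. Deformations of this kind were used by Grunewald and O'Halloran \cite{GO}.

The structure constants of $I(D)$ are affine functions of $D$. Hence, by \S\ref{ssNot}(c), the set
\[
U(I)=\{D\in\Der I\mid I(D)\cong L\}
\]
is locally closed in $\Der I$.

\begin{df}
An ideal $I$ of codimension one is \textit{inert} if $U(I)$ is dense in $\Der I$.
\end{df}

\begin{lemma}\label{lInert}
Suppose that $I$ is not inert. Then for some $D\in\Der I$ there are only finitely many $t$ such that the algebra (\ref{eDef}) is isomorphic to $L$. In particular, $L$ is not rigid.
\end{lemma}

\begin{proof}
Choose $D$ so that $D_0+D$ lies outside the closure of $U(I)$. The set of $t$ for which $D_0+tD$ belongs to this closure is closed in $\F$ and does not contain $1$. So it is finite. If the orbit of $L$ were open, then the set of $t$ with $L_t\cong L$ would be open and nonempty, hence infinite.
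\end{proof}

\subsection{Counting isomorphic ideals}

Denote by $\PP(I)\subset\PP$ the set of those ideals of codimension one which are isomorphic to $I$ as abstract Lie algebras. The isomorphisms need not extend to $L$. The idea of comparing the orbit of $L$ with the family of all extensions of $I$ is due to Carles \cite{Car}. We need an exact count, valid for each individual ideal.

\begin{prop}\label{pCount}
For every ideal $I$ of codimension one, the set $\PP(I)$ is constructible, and
\[
\dim\PP(I)=\dim\Der L-n-(\dim\Der I-\dim U(I)).
\]
\end{prop}

\begin{proof}
Let $\cH$ be the set of pairs $(D,\vp)$, where $D\in\Der I$ and $\vp:I(D)\to L$ is an isomorphism of Lie algebras. It is a closed subvariety of $\Der I\times\GL(L)$. We compute its dimension in two ways, using \S\ref{ssNot}(a),(d).

The projection $(D,\vp)\mapsto D$ has image $U(I)$. Each nonempty fiber is a coset of $\Aut L$. Hence
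\begin{equation}\label{eH1}
\dim\cH=\dim U(I)+\dim\Der L .
\end{equation}

The morphism $(D,\vp)\mapsto\vp(I)$ maps $\cH$ into $\PP(I)$. Let $J\in\PP(I)$. Take any isomorphism of Lie algebras $\vp_0:I\to J$ and any vector $w\in L\setminus J$, and extend $\vp_0$ to a linear map $\vp$ with $\vp(y)=w$. There is exactly one $D$ with $(D,\vp)\in\cH$, namely
\[
D=\vp_0^{-1}\circ(\ad w)|_J\circ\vp_0 .
\]
All points of $\cH$ over $J$ arise in this way. So the image of our morphism is $\PP(I)$, and the fiber over $J$ is isomorphic to $\Aut I\times(L\setminus J)$. It follows that $\PP(I)$ is constructible and
\begin{equation}\label{eH2}
\dim\cH=\dim\PP(I)+\dim\Der I+n .
\end{equation}
It remains to compare (\ref{eH1}) and (\ref{eH2}).
\end{proof}

\begin{cy}\label{cIso}
In a Lie algebra with nonzero center, any two inert ideals are isomorphic.
\end{cy}

\begin{proof}
If $I$ is inert, then $\dim U(I)=\dim\Der I$. By Proposition \ref{pCount} and Theorem \ref{tDer},
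\[
\dim\PP(I)=\dim\Der L-n\ge d-1=\dim\PP .
\]
So the constructible set $\PP(I)$ contains a nonempty open subset of $\PP$. If $I'$ is another inert ideal, the same is true of $\PP(I')$. Since $\PP$ is irreducible, $\PP(I)$ and $\PP(I')$ meet, and $I\cong I'$.
\end{proof}

\subsection{Can all the ideals be isomorphic?}

They can, as the three-dimensional Heisenberg algebra shows. But this imposes two conditions, one on $L$ and one on the ideals.

\begin{lemma}\label{lUni}
If $d\ge2$ and all ideals of codimension one in $L$ are isomorphic, then $L$ is unimodular.
\end{lemma}

\begin{proof}
Let $\tau(a)=\tr\ad a$, and let $J$ be an ideal of codimension one. For $a\in J$, the operator $\ad a$ maps $L$ into $J$, so its trace on $J$ equals $\tau(a)$. Thus $J$ is unimodular if and only if $\tau(J)=0$. If $\tau\ne0$, then $\ker\tau$ is the only unimodular ideal of codimension one. Since $d\ge2$, there are other ideals of codimension one, and they are not isomorphic to $\ker\tau$.
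\end{proof}

The second condition comes from the fact that the bundle of hyperplanes over a projective line has nonzero degree. We give the argument in coordinates.

\begin{prop}\label{pTrace}
If $d\ge2$ and all ideals of codimension one in $L$ are isomorphic to an algebra $I$, then $I$ has a derivation with nonzero trace.
\end{prop}

\begin{proof}
Assume that all derivations of $I$ have trace zero. Then the homomorphism $\det:\Aut I\to\F^*$ has zero differential. As the characteristic is zero, it is trivial on the identity component. So there is an integer $k\ge1$ such that $(\det\alpha)^k=1$ for all $\alpha\in\Aut I$.

Put $m=n-1$. We view a basis of an $m$-dimensional Lie algebra $J$ as a linear isomorphism $e:\F^m\to J$, and write $c(e)$ for the product on $\F^m$ obtained from that of $J$. So $c(e)$ is the table of structure constants. Fix a basis $e^0$ of $I$ and consider the orbit
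\[
\cO=\{c(e^0\gamma)\mid\gamma\in\GL_m\}.
\]
It contains $c(e)$ for every basis $e$ of every algebra isomorphic to $I$. By \S\ref{ssNot}(c), $\cO$ is the quotient of $\GL_m$ by the stabilizer of $c(e^0)$, which is $\Aut I$ written in the basis $e^0$. The function $\det^k$ is constant on the cosets of this stabilizer. Therefore it descends to a regular function $h$ on $\cO$. This function has no zeros and satisfies
\begin{equation}\label{eSemi}
h(c(e\gamma))=(\det\gamma)^k\,h(c(e))\qquad(c(e)\in\cO,\ \gamma\in\GL_m).
\end{equation}

Since $d\ge2$, we can write $L=\F x_1\oplus\F x_2\oplus K$, where the subspace $K$ contains $[L,L]$. Let $e_2,\dots,e_m$ be a basis of $K$. For $(s,t)\ne(0,0)$, the vectors
\[
e(s,t)=(sx_1+tx_2,\ e_2,\ \dots,\ e_m)
\]
form a basis of an ideal of codimension one. All their products lie in $K$, so the structure constants $c(e(s,t))$ are polynomials in $s,t$. By the hypothesis, $c(e(s,t))\in\cO$. Hence
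\[
p(s,t)=h(c(e(s,t)))
\]
is a regular function without zeros on $\F^2\setminus\{(0,0)\}$. By \S\ref{ssNot}(b), it is a polynomial. Applying (\ref{eSemi}) to $\gamma=\mathrm{diag}(\lambda,1,\dots,1)$, we get
\[
p(\lambda s,\lambda t)=\lambda^k p(s,t)\qquad(\lambda\in\F^*).
\]
So $p$ is a binary form of degree $k\ge1$. Over an algebraically closed field, such a form has a zero different from $(0,0)$, a contradiction.
\end{proof}

\section{Nonrigidity and related questions}\label{sMain}

\subsection{Algebras with nonzero center}

\begin{theorem}\label{tMain}
Let $L$ be a Lie algebra with nonzero center such that $\dim L/[L,L]\ge2$. Then there are an ideal $I$ of codimension one and a derivation $D$ of $I$ such that the linear deformation (\ref{eDef}) has $L_t\not\cong L$ for all but finitely many $t\in\F$. In particular, $L$ is not rigid.
\end{theorem}

\begin{proof}
By Lemma \ref{lInert}, it suffices to find an ideal of codimension one which is not inert. Suppose that all of them are inert. Then they are all isomorphic by Corollary \ref{cIso}. Let $I$ be one of them.

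By Lemma \ref{lUni}, $L$ is unimodular. If $D\in U(I)$, then $I(D)\cong L$ is unimodular too. The trace of $\ad y$ on $I(D)$ is $\tr D$, and so $\tr D=0$. Since $U(I)$ is dense in $\Der I$, all derivations of $I$ have trace zero. This contradicts Proposition \ref{pTrace}.
\end{proof}

\begin{theorem}\label{tVergne}
\emph{[Vergne's conjecture]} No nilpotent Lie algebra of dimension $n\ge2$ over an algebraically closed field of characteristic zero is rigid. Its orbit is not open even in the variety of solvable Lie algebras of dimension $n$.
\end{theorem}

\begin{proof}
A nilpotent algebra $L$ of dimension at least $2$ has nonzero center. It also has $d\ge2$, because $L$ is generated by any complement to $[L,L]$, while one element generates a subalgebra of dimension at most one. So Theorem \ref{tMain} applies. The ideal $I$ is nilpotent, and hence all the algebras $L_t$ are solvable.
\end{proof}

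Over $\mathbb C$, we have $L_t\not\cong L$ for all sufficiently small $t\ne0$. So the theorem holds for the classical topology as well.

In the case left open by Carles, the deformation does not leave the class of nilpotent algebras.

\begin{cy}\label{cNil}
Let $L$ be nilpotent, $n\ge2$, and suppose that all derivations of all ideals of codimension one in $L$ are nilpotent. Then the orbit of $L$ is not open in the variety of nilpotent Lie algebras of dimension $n$.
\end{cy}

\begin{proof}
Take $L_t$ as in Theorem \ref{tMain}. Each inner derivation of $L_t$ maps $L_t$ into $I$ and restricts to a derivation of $I$. Hence it is nilpotent, and $L_t$ is nilpotent by Engel's theorem.
\end{proof}

\begin{cy}\label{cRigid}
If $L$ is rigid and has nonzero center, then either $L=[L,L]$, or $[L,L]$ has codimension one and $\dim\Der L=\dim L$.
\end{cy}

\begin{proof}
We have $d\le1$ by Theorem \ref{tMain}. If $d=1$, then $\PP$ is a point, and the ideal $[L,L]$ is inert by Lemma \ref{lInert}. Now apply Proposition \ref{pCount}.
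\end{proof}

\subsection{Examples}

Recall that a Lie algebra with $H^2(L,L)=0$ is rigid \cite{NR}. The first two examples show that neither hypothesis of Theorem \ref{tMain} can be dropped.

\begin{enumerate}
\item[1.] The algebra $\mathfrak{gl}_2=\mathfrak{sl}_2\times\F$ has nonzero center and $d=1$. It is rigid, by Whitehead's lemmas and the K\"unneth formula.

\item[2.] The algebra $A$ of Example \ref{exA} has $H^i(A,A)=0$ for all $i$. By the K\"unneth formula, $A\times A$ is rigid. Here $d=2$ and the center is zero.

\item[3.] If $\dim\Der L>n+d-1$, then no ideal is inert by Proposition \ref{pCount}, and any $I$ will do in Theorem \ref{tMain}. In the case of equality, a general ideal may fail. Let $L=A\times\F z$, as in Example \ref{exSharp}. Every ideal of codimension one other than $\langle f,z\rangle$ is isomorphic to $A$. It is inert, since all derivations of $A$ are inner and so $A(D)\cong L$ for every $D$. The one remaining ideal gives the deformation $[e,f]=f$, $[e,z]=tz$, which has zero center for $t\ne0$. This is why the proof has to deal with all points of $\PP$.
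\end{enumerate}

\subsection{Earlier results and remaining questions}\label{ssEarlier}

Carles \cite{Car} showed that a rigid algebra whose radical is not nilpotent has $\dim\Der L=\dim L$. For such algebras, Corollary \ref{cRigid} is essentially his. What is new is the case of a nilpotent radical. For nilpotent $L$, his results reduce the conjecture to \textit{characteristically nilpotent} algebras, those with only nilpotent derivations. The first algebra of this kind was found by Dixmier and Lister \cite{DL}, and they exist in every dimension from $7$ on. The algebras of dimension $7$ are treated by Herrera-Granada and Tirao in \cite{HT}. Tirao and Vera \cite{TV} proved that there are no rigid filiform algebras of dimension at most $11$, and further families are considered in \cite{BTS}. These papers construct deformations explicitly. Theorem \ref{tMain} shows that a nontrivial deformation of the form (\ref{eDef}) is always available.

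Grunewald and O'Halloran \cite{GO} made the stronger conjecture that every nilpotent Lie algebra of dimension at least $2$ is a \textit{proper degeneration}, that is, lies in the closure of another orbit. It is proved in \cite{HT} for algebras with a nonzero semisimple derivation. We do not settle it in general. An orbit meets the line (\ref{eDef}) in a finite or a cofinite set, so Theorem \ref{tMain} gives only an alternative: either $L$ is a proper degeneration of a solvable algebra, or $L$ lies on a line of solvable algebras which meets infinitely many isomorphism classes.

Finally, both assumptions on $\F$ have been used. We make no claim in positive characteristic. For a real nilpotent Lie algebra, Theorem \ref{tVergne} applies to the complexification, but the ideal $I$ that it provides need not be defined over $\mathbb R$.

\begin{thebibliography}{BTS}

\bibitem[BO]{BO} Bahturin, Yu.; Olshanskii, A., \textit{Nilpotent algebras, implicit function theorem, and polynomial quasigroups}. arXiv preprint, August 2022.

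\bibitem[BTS]{BTS} Barrionuevo, J.; Tirao, P.; Sulca, D., \textit{Deformations and rigidity in varieties of Lie algebras}. J. Pure Appl. Algebra \textbf{227} (2023).

\bibitem[Bor]{Bor} Borel, A., Linear Algebraic Groups. Second edition. Graduate Texts in Mathematics \textbf{126}, Springer, 1991.

\bibitem[Car]{Car} Carles, R., \textit{Sur la structure des alg\`ebres de Lie rigides}. Ann. Inst. Fourier \textbf{34} (1984), no.~3, 65--82.

\bibitem[Dix]{Dix} Dixmier, J., \textit{Cohomologie des alg\`ebres de Lie nilpotentes}. Acta Sci. Math. (Szeged) \textbf{16} (1955), 246--250.

\bibitem[DL]{DL} Dixmier, J.; Lister, W. G., \textit{Derivations of nilpotent Lie algebras}. Proc. Amer. Math. Soc. \textbf{8} (1957), 155--158.

\bibitem[EN]{EN} Eagon, J. A.; Northcott, D. G., \textit{Ideals defined by matrices and a certain complex associated with them}. Proc. Roy. Soc. London Ser. A \textbf{269} (1962), 188--204.

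\bibitem[GO]{GO} Grunewald, F.; O'Halloran, J., \textit{Deformations of Lie algebras}. J. Algebra \textbf{162} (1993), 210--224.

\bibitem[Har]{Har} Hartshorne, R., Algebraic Geometry. Graduate Texts in Mathematics \textbf{52}, Springer, 1977.

\bibitem[HT]{HT} Herrera-Granada, J. F.; Tirao, P., \textit{The Grunewald--O'Halloran conjecture for nilpotent Lie algebras of rank $\ge1$}. Comm. Algebra \textbf{44} (2016), 2180--2192.

\bibitem[NR]{NR} Nijenhuis, A.; Richardson, R. W., \textit{Deformations of Lie algebra structures}. J. Math. Mech. \textbf{17} (1967), 89--105.

\bibitem[Ric]{Ric} Richardson, R. W., \textit{On the rigidity of semi-direct products of Lie algebras}. Pacific J. Math. \textbf{22} (1967), 339--344.

\bibitem[TV]{TV} Tirao, P.; Vera, S., \textit{There are no rigid filiform Lie algebras of low dimension}. J. Lie Theory \textbf{29} (2019), 391--412.

\bibitem[Tog]{Tog} T\^og\^o, S., \textit{Outer derivations of Lie algebras}. Trans. Amer. Math. Soc. \textbf{128} (1967), 264--276.

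\bibitem[Ver]{Ver} Vergne, M., \textit{Cohomologie des alg\`ebres de Lie nilpotentes. Application \`a l'\'etude de la vari\'et\'e des alg\`ebres de Lie nilpotentes}. Bull. Soc. Math. France \textbf{98} (1970), 81--116.

\end{thebibliography}
\end{document}
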